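\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{\bf Generic non-existence of quasi-periodic solutions\\ for forced Schr\"odinger equations\\ on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

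\begin{abstract}
We prove that KAM theory for the forced Schr\"odinger equation breaks down in space dimension two, and that it does so generically. On any closed surface, take a $C^\infty$-generic metric among those with an elliptic closed geodesic, a generic real potential and a generic forcing term, depending on at least three angles. Then there is no quasi-periodic solution, even in $L^2$, for \emph{any} Diophantine frequency, \emph{any} mass and \emph{any} non-zero size of the perturbation. On the sphere and on the torus these metrics are $C^2$-dense. It follows that every closed manifold of dimension at least two carries a metric for which the existence theorem known on flat tori is false. The obstruction is topological: the singular sites contain a two-dimensional lattice on which the equation acts as a Chern insulator.
\end{abstract}

\tableofcontents

\section{Introduction}

In more than one space dimension, small divisor theory for Hamiltonian PDEs has been developed on manifolds whose Laplace spectrum is essentially explicit. A model problem is the forced nonlinear Schr\"odinger equation (NLS)
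\begin{equation}\label{nls}
\ii u_t-\Delta_g u+mu=\e\,{\tt f}(\om t,x,u),\qquad x\in M,
\end{equation}
on a closed Riemannian manifold $(M,g)$. Here ${\tt f}=\partial_{\bar u}{\tt H}$ with ${\tt H}$ real, and $\om\in\RR^d$ is Diophantine: for some $n\in\NN$,
\begin{equation}\label{dioph}
|\om\cdot l|\ge n^{-1}|l|^{-n},\qquad \forall\, l\in\ZZ^d\setminus\{0\}.
\end{equation}
The typical theorem provides, for every smooth ${\tt f}$, a solution $u(\om t,x)$ for a set of frequencies whose measure becomes full as $\e\to0$. Berti, Corsi and Procesi \cite{BCP} considered compact Lie groups and homogeneous manifolds, and raised the question whether such a theorem can be true on an arbitrary compact manifold.

We show that for NLS the answer is negative in every dimension greater than one. The obstruction is already present for ${\tt f}=V(\f,x)u+b(\f,x)$ with $V$ real. In this case quasi-periodic solutions correspond to solutions $u(\f,x)$ of
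\begin{equation}\label{main}
\ii\om\cdot\partial_\f u-\Delta_gu+mu=\e(Vu+b),\qquad \f\in\TT^d .
\end{equation}

Let $M$ be a closed surface and let $\Omega\subseteq M$ be a non-empty open set, for instance $M$ itself. We call a closed geodesic \emph{elliptic} if its linearised Poincar\'e map has non-real eigenvalues. The smooth metrics having an elliptic closed geodesic in $\Omega$ form a non-empty open set $\mathcal E(\Omega)$. With the $C^\infty$ topology,
$$
\mathcal X:=\mathcal E(\Omega)\times C^\infty(\TT^d\times M;\RR)\times C^\infty(\TT^d\times M;\CC)
$$
is a Baire space.

\begin{theo}\label{thm:main}
Let $M$ be any closed surface and $d\ge3$. There is a residual set $\mathcal R\subset\mathcal X$ such that, for $(g,V,b)\in\mathcal R$, equation \eqref{main} has no solution in $L^2(\TT^d\times\Omega)$, for any Diophantine $\om\in\RR^d$, any $\e\ne0$ and any $m\in\RR$.
\end{theo}

Solutions are meant in the sense of distributions on $\TT^d\times\Omega$. Hence the conclusion is unchanged if one adds any nonlinear term vanishing for $x\in\Omega$.

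The class of metrics is large. By Contreras and Mazzucchelli \cite{CM}, $\mathcal E(M)$ and the Anosov metrics together form a $C^2$-open and dense set. On $S^2$ and $\TT^2$ there are no Anosov metrics, so there the metrics of Theorem \ref{thm:main} are $C^2$-dense. They also accumulate in $C^\infty$ on the round metric and on every flat one, since a slight bulge creates an elliptic closed geodesic.

\begin{coro}\label{cor:dim}
Let $d\ge3$. Every closed manifold of dimension at least two carries a smooth metric and smooth $V$, $b$, with $V$ real, such that \eqref{main} has no $L^2$ solution for any Diophantine $\om$, any $\e\neq0$ and any $m$.
\end{coro}

The dimension is optimal, because the existence theorem holds on the circle \cite{BB}. Moreover, solutions cannot be recovered by allowing more general recurrent motions, nor by means of higher order terms.

\begin{coro}\label{cor:dyn}
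Let $(g,V,b)$ be as in Theorem \ref{thm:main} or Corollary \ref{cor:dim}, let $\om$ be Diophantine, $\e\ne0$ and $m\in\RR$.

(i) For ${\tt f}=Vu+b$, every solution $u\in C(\RR;L^2(M))$ of \eqref{nls} is unbounded in $L^2(M)$ on $t\ge0$.

(ii) Let ${\tt f}=Vu+\mu b+{\tt f}_1$, where ${\tt f}_1$ is continuous and uniformly $o(|u|)$, for example $\pm|u|^2u$. For every $C$ and all small $\mu>0$, \eqref{nls} has no solution $u(\om t,x)$ with $\sup|u|\le C\mu$.
\end{coro}

We do not treat one or two frequencies, Anosov metrics, or the wave equation. Nor does part (ii) exclude nonlinear solutions which are much larger than the forcing.

On tori of dimension at least two, quasi-periodic solutions of NLS were constructed by Bourgain \cite{Bo}, Eliasson--Kuksin \cite{EK} and Berti--Bolle \cite{BB}, and on arbitrary flat tori by Berti--Maspero \cite{BM}. For other geometries see \cite{BCP,CHP} (Lie groups) and \cite{BBP,FGN} (periodic solutions and reducibility on Zoll manifolds). These proofs use that the singular sites, namely the modes with a small divisor, form well separated clusters. On a general manifold such a separation is not available. Theorem \ref{thm:main} shows that this is not just a limitation of the method.
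\\[2mm]
{\it Ideas of the proof.} Call $L$ the linear operator in \eqref{main}. If $Lu=\e b$ with $u\in L^2$, then $|\langle b,w\rangle|\le C\|Lw\|$ for all test functions $w$. As in the theory of local non-solvability, we violate this inequality with quasimodes and conclude by Baire's theorem. The quasimodes are obtained in four steps.
\begin{enumerate}
\item A small perturbation near an elliptic geodesic creates a one-parameter family of closed geodesics. Waves of frequency $1/\hbar$ travelling along it are governed by an operator $D_z^2+U(z)$ in the transversal variable. A further change of the metric of size $\hbar^2U$ produces \emph{any} potential $U$.
\item We choose for $U$ a multi-soliton potential whose spectrum contains many fine arithmetic progressions. There are enough of them to match every Diophantine $\om$ in the class \eqref{dioph}.
\item For the matching progression the singular sites form a copy of $\ZZ^2$. On it $L$ acts as a Chern insulator in a weak electric field.
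\item By the bulk-edge correspondence this operator has extended states. They give quasimodes with error $\delta$ which have size about $\delta^{1/2}$ on modes that do not depend on $\delta$.
\end{enumerate}
All the scales in the construction are fixed powers of a small parameter $h$, whereas $\delta$ can be an arbitrary power of $h$. This is why the result holds in the $C^\infty$ topology.

Several ingredients come from elsewhere. That a Chern number forces transport in the frequency lattice of a driven finite-dimensional system is the topological frequency conversion of Martin, Refael and Halperin \cite{MRH}; see also \cite{CMC}, and \cite{Kr,Az} for topological obstructions for cocycles. Creating curves of periodic points near an elliptic point is a familiar device for area-preserving maps \cite{GT,As}. The reduction along closed orbits is the averaging method of Weinstein and Colin de Verdi\`ere, see \cite{HS}. The reflectionless potentials are those of Kay and Moses \cite{KM}, and we use the bulk-edge correspondence in the form proved by Drouot and Zhu \cite{DZ}.

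\section{Bands of closed geodesics and quasimodes}

We write $\|\cdot\|_r$ for Sobolev norms, $\|\cdot\|$ for $L^2$ and operator norms, and $D=-\ii\partial$. For $n\in\NN$ we denote by $\cP_n$ the compact set of parameters $\la=(\om,\e,m)$ which satisfy \eqref{dioph} and
$$
|\om|\le n,\qquad n^{-1}\le|\e|\le n,\qquad |m|\le n .
$$

\subsection{Main technical results}

\begin{defi}{\bf (Band)}
A band for $(g,V)$ is a smooth map $\gamma:(\RR/T\ZZ)\times I\to\Omega$, where $I$ is an open interval, such that
\begin{itemize}
\item[\rm(B1)] each $s\mapsto\gamma(s,z)$ is a unit speed geodesic, and $\partial_z\gamma\perp\partial_s\gamma$;
\item[\rm(B2)] for some $s_0>0$, $\gamma$ maps $\{|s|<s_0\}$ diffeomorphically onto an open set, and maps no other point into this set;
\item[\rm(B3)] none of these geodesics has the identity as linearised Poincar\'e map;
\item[\rm(B4)] $V$ is a trigonometric polynomial in $\f$, and the average $\bar V(\f):=T^{-1}\int_0^TV(\f,\gamma(s,z))\,ds$ does not depend on $z$.
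\end{itemize}
\end{defi}

\begin{prop}\label{prop:band}{\bf (Density of bands)}
For every $r$, the pairs $(g,V)$ having a band are $C^r$-dense in $\mathcal E(\Omega)\times C^\infty(\TT^d\times M;\RR)$.
\end{prop}

\begin{theo}\label{thm:qm}{\bf (Quasimodes)}
Let $d\ge3$, let $(g,V)$ have a band, and fix $n,r,r',\ell\in\NN$. There are a constant $C_*$ and smooth real functions $\rho_h(x)$, $V_h(\f,x)$, with $\rho_h\to1$ and $V_h\to V$ in $C^r$ as $h\to0$, such that the operators
$$
L^h_\la:=\ii\om\cdot\partial_\f-\rho_h\Delta_g\rho_h+m-\e V_h
$$
have the following property. Let $A\ge C_*$, let $h$ be small enough depending on $A$, and set $\delta:=h^A$. For every $\la\in\cP_n$ there are $w_1,\dots,w_\ell\in C_c^\infty(\TT^d\times\Omega)$ with
\begin{gather}
\|L^h_\la w_i\|\le C\delta,\qquad \|w_i\|+\|\partial_\f w_i\|\le C\delta^{-1},\label{qm1}\\
\Big\|\sum_ic_iw_i\Big\|_{-r'}\ge h^{C_*}\delta^{1/2}|c|,\qquad\forall\,c\in\CC^\ell,\label{qm2}
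\end{gather}
where $C$ does not depend on $h$ and $\la$.
\end{theo}

\subsection{Two model operators}

The proof of Theorem \ref{thm:qm} rests on two independent statements. The first concerns $H=D_z^2+U$ on $L^2(\RR)$.

\begin{prop}\label{prop:1d}{\bf (Prescribed eigenvalues)}
There are $Z>0$ and $\psi\in C_c^\infty((-Z,0);[0,1])$ such that the following holds for every $C_0$ and all large even $N$. Let $\mathcal N$ be a set of even integers in $[N/2,3N/5]$. For $\nu\in\mathcal N$ let $\Sigma_\nu\subset[-C_0,C_0]$ be non-empty and $N^{-1}$-separated, with $\sum_\nu\#\Sigma_\nu\le\sqrt N$. Then there is a smooth real $U$ with
\begin{equation}\label{Ubounds}
|U^{(k)}|\le C_kN^{k+2}\quad\forall\,k\ge0,\qquad |U(z)|\le N^2/10\quad\mbox{for }|z|\ge Z,
\end{equation}
such that, for each $\nu\in\mathcal N$, the spectrum of $H$ within distance $N/2$ of $-\nu^2$ consists of the simple eigenvalues $-\nu^2+\varsigma$, $\varsigma\in\Sigma_\nu$. They have real normalised eigenfunctions satisfying $\|\phi_\varsigma\|_{L^2(|z|\ge Z)}\le e^{-N}$ and
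\begin{equation}\label{rankone}
\int\psi\,\phi_\varsigma\phi_{\varsigma'}\,dz=\frac{\psi_\nu+O(N^{-1/3})}{\#\Sigma_\nu},\qquad\forall\,\varsigma,\varsigma'\in\Sigma_\nu,
\end{equation}
for some $\psi_\nu\in[1/7,1]$.
\end{prop}

The second concerns the translation invariant operator $\cM$ on $\ell^2(\ZZ^2;\CC^3)$ with symbol
\begin{equation}\label{chern}
\cM(k)v:=\ii\,\mathbf d(k)\times v,\qquad \mathbf d(k):=(\sin k_1,\ \sin k_2,\ 1+\cos k_1+\cos k_2).
\end{equation}
The matrix $\cM(k)$ is Hermitian with zero diagonal. Its eigenvalues are $0$ and $\pm|\mathbf d(k)|$, where $|\mathbf d|^2=1+2(1+\cos k_1)(1+\cos k_2)\in[1,9]$. The south pole is a regular value of $\mathbf d/|\mathbf d|$ with the single preimage $(\pi,\pi)$, so this map has degree $\pm1$. The top eigenbundle is the pull-back of $TS^2$, hence its Chern number is $\pm2$.

\begin{prop}\label{prop:edge}{\bf (Edge states)}
For every $K_0\ge2$ there are $c,C>0$ with the following property. Let $\alpha\in\RR^2$, $0<|\alpha|\le c$, and $\exp(-|\alpha|^{-1/2})\le\delta\le|\alpha|/20$. Let $R$ be self-adjoint, with $\|R\|\le1/20$ and $R(y,y')=0$ for $|y-y'|>K_0$. Then there is $v$ supported in $\{|\alpha\cdot y|\le6,\ |y|\le2/\delta\}$ such that
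$$
\|v\|\le1,\qquad\|(\cM+\alpha\cdot y+R)v\|\le C\delta,\qquad\max_{|y|\le10/|\alpha|}|v(y)|^2\ge c|\alpha|\delta .
$$
\end{prop}

Propositions \ref{prop:band} and \ref{prop:1d} are proved in Sections \ref{sec:band} and \ref{sec:1d}, Theorem \ref{thm:qm} in Section \ref{sec:qm}, and Proposition \ref{prop:edge} in the Appendix.

\section{Applications to NLS}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal Z_n\subset\mathcal X$ be the set of triples for which \eqref{main} has, for some $\la\in\cP_n$, a solution of norm at most $n$ in $L^2(\TT^d\times\Omega)$, with respect to a fixed smooth measure. By weak compactness $\mathcal Z_n$ is closed. We prove that it has empty interior. The theorem then follows with $\mathcal R:=\mathcal X\setminus\bigcup_n\mathcal Z_n$.

Every non-empty open subset of $\mathcal X$ contains a non-empty set $\mathcal O$ which is open in some $C^r$ topology. By Proposition \ref{prop:band} there is $(g,V,b)\in\mathcal O$ such that $(g,V)$ has a band. We apply Theorem \ref{thm:qm} with
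$$
r':=r+d+3,\qquad \ell:=4d+9,\qquad A:=4C_*+4 .
$$
Let $(e_k)$ be an orthonormal eigenbasis of the positive Laplacian of $\TT^d\times M$, with eigenvalues $\mu_k$, and let $\xi_k$ be independent standard complex Gaussians. The series $\beta:=\sum_k\xi_k(1+\mu_k)^{-r'/2}e_k$ converges almost surely in $C^r$, and $\mathbb E|\langle\beta,w\rangle|^2=\|w\|_{-r'}^2$. Consider the random triple
\begin{equation}\label{triple}
\big(\rho_h^{-2}g,\ V_h,\ \rho_h(b+h\beta)\big),
\end{equation}
which tends to $(g,V,b)$ in $C^r$ as $h\to0$.

Suppose that for this triple \eqref{main} has a solution $u$ of norm at most $n$, for some $\la'=(\om',\e',m')\in\cP_n$. On a surface the Laplacian of $\rho_h^{-2}g$ is $\rho_h^2\Delta_g$. Hence
$$
L^h_{\la'}(u/\rho_h)=\e'(b+h\beta)\qquad\mbox{on }\TT^d\times\Omega .
$$
Fix a $\delta^2$-net of $\cP_n$ with $O(\delta^{-2d-4})$ points. Let $\la$ be a point of the net closest to $\la'$, and let $w_i$ be its quasimodes. By \eqref{qm1} we have $\|L^h_{\la'}w_i\|\le C\delta$. Since $L^h_{\la'}$ is symmetric,
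\begin{equation}\label{event}
|\langle b+h\beta,w_i\rangle|\le C\delta,\qquad i=1,\dots,\ell .
\end{equation}
For a fixed $\la$, the Gaussian vector $(\langle h\beta,w_i\rangle)_i$ has covariance at least $h^{2C_*+2}\delta=\delta^{3/2}$, by \eqref{qm2}. So \eqref{event} has probability $O(\delta^{\ell/2})$, and it occurs at some point of the net with probability $O(\delta^{1/2})$.

Therefore there are triples \eqref{triple}, arbitrarily $C^r$-close to $(g,V,b)$, for which no such $u$ exists. By weak compactness this property survives an $L^2$-small change of the third component, which may thus be taken smooth. We have found a point of $\mathcal O\setminus\mathcal Z_n$. \qed

\subsection{Proof of Corollaries \ref{cor:dim} and \ref{cor:dyn}}

For surfaces Corollary \ref{cor:dim} is contained in Theorem \ref{thm:main}. In dimension $k\ge3$, apply the theorem on $S^2$ with $\Omega$ an equatorial annulus, and let $\Omega'$ be a slightly larger annulus. The boundary of a tube around a circle in $\RR^k$ is $S^1\times S^{k-2}$, so $\Omega'\times S^{k-2}$ embeds in a coordinate ball of the given manifold. Near $\overline\Omega\times S^{k-2}$ take the product metric and the functions $V,b$, and extend them smoothly. The average over $S^{k-2}$ of an $L^2$ solution would solve \eqref{main} on $\TT^d\times\Omega$. This proves Corollary \ref{cor:dim}.

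If a solution $u(t)$ as in Corollary \ref{cor:dyn}(i) were bounded, the functionals $w\mapsto\frac1{t_0}\int_0^{t_0}\langle w(\om t),u(t)\rangle dt$ on $C(\TT^d;L^2(M))$ would converge along a sequence $t_0\to\infty$. By equidistribution the limit is bounded by $C\|w\|$, so it is represented by an element of $L^2(\TT^d\times M)$. Integration by parts in $t$ shows that this element solves \eqref{main}, a contradiction. In (ii), if solutions existed along a sequence $\mu\to0$, a weak limit of $u/\mu$ would solve \eqref{main}. \qed

\section{Proof of Proposition \ref{prop:band}}\label{sec:band}

We may assume that $V$ is a trigonometric polynomial in $\f$. Let $\gamma_0\subset\Omega$ be a prime elliptic closed geodesic, and let $J$ be large depending on $r$.

The theorem of Klingenberg and Takens \cite{KT} states that a $C^\infty$-small perturbation of the metric brings a finite jet of the Poincar\'e map $F$ of $\gamma_0$ into any given open, dense, conjugation invariant set of symplectic jets. We may thus assume that there are no resonances up to order $2J+2$ and that the first Birkhoff coefficient is not zero. In a suitable smooth coordinate $y\in\CC$,
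$$
F(y)=F_0(y)+O(|y|^{2J+1}),\qquad F_0(y)=e^{2\pi\ii\varpi(|y|^2)}y,\qquad\varpi(0)\notin\ZZ,\quad\varpi'(0)\ne0 .
$$

Let $q$ be a large prime. We write $O_*$ for a function which is $O(q^{-J+C_k})$ in every $C^k$, with $C_k$ independent of $J$. In the coordinates $\mathcal I:=q|y|^2\asymp1$ and $z:=\arg y$, the map $F_0$ is a rotation up to $O(1/q)$ in every $C^k$, and $F-F_0=O_*$. The discrete Gronwall lemma gives
\begin{equation}\label{iterates}
F^i=F_0^i+O_*,\qquad0\le i\le q .
\end{equation}
Choose $\mathcal I\asymp1$ with $q\varpi(\mathcal I/q)\in\ZZ$, and denote by $y(z)$ the corresponding circle. As $q$ is prime, the $F_0$-orbit of $y(z)$ is $\{y(z+2\pi i/q)\}_{0\le i<q}$. On this circle $F_0^q$ is the identity and $DF_0^q$ is a shear of size $\asymp1$.

\medskip\noindent{\it Step 1: a region which is visited only once.}
Take Fermi coordinates $(x_1,x_2)$ at a simple point of $\gamma_0=\{x_2=0\}$, and use $\{x_1=0\}$ as Poincar\'e section. Locally, the geodesic with datum $y$ is a graph $x_2=Y(x_1;y)$. The function $q^{1/2}Y(0;y(z))$ is $C^\infty$-close to a sinusoid of amplitude $\asymp1$. So it has a unique maximum, which is non-degenerate and which we place at $z=0$.

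Set $z_*:=\pi/(2q)$ and $x_*:=Y(0;y(z_*))$. For $|z-z_*|\le1/(2q)$ and $0<i<q$, Taylor's formula gives
$$
|\partial_zY(0;y(z))|\asymp q^{-3/2},\qquad Y(0;y(z+2\pi i/q))\le x_*-cq^{-5/2}.
$$
All the slopes are $O(q^{-1/2})$. Hence, by \eqref{iterates}, the geodesic issued from such a $y(z)$ meets the box
$$
\mathcal Q:=\{|x_1|\le q^{-3},\ |x_2-x_*|\le q^{-3}\}
$$
in none of its returns $1,\dots,q-1$.

\medskip\noindent{\it Step 2: closing.}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$. We join the end of the $q$-th turn to the beginning of the first one by the arc
$$
x_2=\big(1-\chi(q^3x_1)\big)Y(x_1;F^qy(z))+\chi(q^3x_1)Y(x_1;y(z)).
$$
These arcs foliate $\mathcal Q$. Their unit normal $\mathbf n$ is vertical up to $O(q^{-1/2})$. Its first derivatives are $O(q)$, and the higher ones are bounded by powers of $q$. The geodesic curvature $\mathsf k$ of the arcs is $O_*$ and vanishes for $|x_1|\ge q^{-3}/2$.

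Solve $\partial_{\mathbf n}f=\mathsf k$ in $\mathcal Q$ with $f=0$ on $\{x_2=x_*\}$. Then $f=O_*$, and $f$ vanishes near the vertical sides of $\mathcal Q$. Multiply $f$ by a cut-off in $x_2$, equal to $1$ for $|x_2-x_*|\le q^{-3}/2$, so that it is supported in $\mathcal Q$. For the metric $e^{2f}g$ the curvature is $e^{-f}(\mathsf k-\partial_{\mathbf n}f)$. Therefore the closed curves with $|z-z_*|<q^{-2}$ are geodesics of $e^{2f}g$.

By the first variation formula they have a common length $T$, and (B1) holds if arc length is measured from an orthogonal curve through $(0,x_*)$. Step 1 gives (B2) with $s_0=q^{-4}$. The return map of the new metric is again $F_0+O_*$ and satisfies \eqref{iterates}, which gives (B3).

\medskip\noindent{\it Step 3: the average of $V$.}
Let $\widetilde V(\f,y)$ be the integral of $V$ along the $g$-geodesic with datum $y$, up to its first return. The integral of $V$ over the closed geodesic of index $z$ is
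$$
\sum_{i=0}^{q-1}\widetilde V(\f,y(z+2\pi i/q))+O_* .
$$
The sum retains only those Fourier modes in $z$ which are multiples of $q$. Since $\widetilde V(\f,y(z))$ is smooth uniformly in $q$, the average $\bar V(\f,z)$ satisfies $\bar V(\f,z)-\bar V(\f,z_*)=O_*$.

We subtract from $V$ this difference, multiplied by a function of $s$ with mean one supported in $|s|<s_0$, and by a cut-off equal to $1$ near $z_*$. The correction is $O_*$, and (B4) holds on a smaller interval $I$. For $J$ large, both perturbations tend to zero in $C^r$ as $q\to\infty$. \qed

\section{Proof of Proposition \ref{prop:1d}}\label{sec:1d}

\subsection{Reflectionless potentials}

We recall the construction of \cite{KM}; see also \cite{GGKM}. Given finitely many distinct exponents $\kappa_j>0$ and constants $\mathsf c_j>0$, set
$$
\mathbf e_j(z):=\mathsf c_j^{1/2}e^{\kappa_jz},\quad\Gamma(z):=\int_{-\infty}^z\mathbf e\,\mathbf e^T,\quad\phi:=(1+\Gamma)^{-1}\mathbf e,\quad U:=-4\sum_j\kappa_j\phi_j^2 .
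$$
The spectrum of $H=D_z^2+U$ is $[0,\infty)$ together with the eigenvalues $-\kappa_j^2$, whose normalised eigenfunctions are the $\phi_j$. The potential $U(-z)$ arises from the same exponents and the constants
\begin{equation}\label{reflect}
\mathsf c_j'=\frac{4\kappa_j^2}{\mathsf c_j}\prod_{k\ne j}\Big(\frac{\kappa_j+\kappa_k}{\kappa_j-\kappa_k}\Big)^2 .
\end{equation}
The map $\mathcal Tu:=u-\phi^T\int_{-\infty}^z\mathbf eu$ sends $\mathbf e_j$ to $\phi_j$. It sends $e^{\kappa z}$ to the solution of $Hf=-\kappa^2f$ asymptotic to $e^{\kappa z}$ at $-\infty$.

Let $\mathcal F_z:=\sum_j\mathbf e_j\otimes\mathbf e_j$ on $L^2(-\infty,z)$. For real combinations $u_1,u_2$ of increasing exponentials,
\begin{equation}\label{gram}
\int_{-\infty}^z\mathcal Tu_1\,\mathcal Tu_2=\langle(1+\mathcal F_z)^{-1}u_1,u_2\rangle_{L^2(-\infty,z)} .
\end{equation}
Indeed the right hand side is $\int^zu_1u_2-(\int^z\mathbf eu_1)^T(1+\Gamma)^{-1}\int^z\mathbf eu_2$, and its derivative in $z$ is $\mathcal Tu_1\,\mathcal Tu_2$.

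The exponents $1,\dots,N$, with the constants $\mathsf c_\nu^0$ determined by $\mathsf c=\mathsf c'$, give the P\"oschl--Teller potential $-N(N+1)\cosh^{-2}z$. We mark its data by a superscript $0$. To define $U$, we replace each exponent $\nu\in\mathcal N$ by the exponents $(\nu^2-\varsigma)^{1/2}$, $\varsigma\in\Sigma_\nu$, each with the constant $\mathsf c^0_\nu/\#\Sigma_\nu$. The assertion about the spectrum is then clear.

\subsection{Size and decay}

Any $f$ in the span of the $\phi_j$ has $\langle Hf,f\rangle\le0$. So $|f(z)|^2\le\|f\|\|f'\|\le\|U\|_\infty^{1/2}\|f\|^2$, that is $\sum_j\phi_j^2\le\|U\|_\infty^{1/2}$. Since $|U|\le4N\sum_j\phi_j^2$, we get
\begin{equation}\label{sumphi}
|U|\le16N^2,\qquad\sum_j\phi_j^2\le4N .
\end{equation}
The system $\phi_j''=(\kappa_j^2+U)\phi_j$ gives, by interpolation and induction, $|\phi^{(k)}|\le C_kN^{k+1/2}$ for the vector $\phi$. This is the first bound in \eqref{Ubounds}.

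Next we bound \eqref{reflect}. Let $i$ be the integer closest to $\kappa_j$, and select one exponent near each of the other integers in $[1,N]$. Before squaring, the selected exponents contribute at most $(4N)^N/((i-1)!(N-i)!)$ to the product, and the remaining ones at most $(4N^3)^{\sqrt N}$. The same estimate shows that $1\le\mathsf c_\nu^0\le e^{CN}$. Hence $\mathsf c_j,\mathsf c_j'\le e^{CN}$ with an absolute constant $C$.

By \eqref{gram}, $\int_{-\infty}^z\phi_j^2\le\mathsf c_je^{2\kappa_jz}/(2\kappa_j)$, and similarly at $+\infty$ with $\mathsf c_j'$. So there is an absolute $Z>2$ such that
$$
\|\phi_j\|_{L^2(|z|\ge Z-1)}\le e^{-N}\qquad\mbox{if }\kappa_j\ge N/200,
$$
and the same holds for the $\phi^0_\nu$. As $\|\phi_j'\|\le4N$, these exponents contribute $o(1)$ to $U$ on $|z|\ge Z$. By \eqref{sumphi} the others contribute at most $16N^2/200$. This proves \eqref{Ubounds}.

\subsection{Matrix elements}

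Let $f_\kappa:=\mathcal T^0e^{\kappa z}=e^{\kappa z}\,{}_2F_1\big(-N,N+1;1+\kappa;\frac{1+\tanh z}2\big)$. Since $N$ is even, Bailey's summation formula gives
$$
f_\kappa(0)=\prod_{i=1}^{N/2}\frac{\kappa-2i+1}{\kappa+2i} .
$$
In particular the Dirichlet eigenvalues of $H^0$ on $(-\infty,0)$ are the $-k^2$ with $k<N$ odd.

Let $\nu\in\mathcal N$ and $|\kappa^2-\nu^2|\le C_0$. As $\nu$ is even, $f_\nu(0)/f_\kappa(0)=1+O(N^{-1}\log N)$, and $-\kappa^2$ is at distance at least $N/2$ from the Dirichlet spectrum. The function $u:=f_\kappa f_\nu(0)/f_\kappa(0)-f_\nu$ vanishes at $0$ and solves $(H^0+\kappa^2)u=(\nu^2-\kappa^2)f_\nu$. Therefore, in $L^2(-\infty,0)$,
\begin{equation}\label{jost}
\|f_\kappa-f_\nu\|\le CN^{-1}\log N\,\|f_\nu\| .
\end{equation}

Fix $z\le0$ and set $S:=(1+\mathcal F_z^0)^{-1/2}$. Let $\xi_\nu$ and $\xi_{\nu,\varsigma}$ be the images under $S$ of the exponentials $(\mathsf c_\nu^0)^{1/2}e^{\kappa\,\cdot}$, with $\kappa=\nu$ and $\kappa=(\nu^2-\varsigma)^{1/2}$ respectively. By \eqref{gram} and \eqref{jost},
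$$
\|\xi_\nu\|^2=\int_{-\infty}^z(\phi_\nu^0)^2\le1,\qquad\|\xi_{\nu,\varsigma}-\xi_\nu\|\le CN^{-1}\log N .
$$
Since $\#\mathcal N\le\sqrt N$, it follows that
$$
S(1+\mathcal F_z)S-1=\sum_{\nu\in\mathcal N}\frac1{\#\Sigma_\nu}\sum_{\varsigma\in\Sigma_\nu}(\xi_{\nu,\varsigma}\otimes\xi_{\nu,\varsigma}-\xi_\nu\otimes\xi_\nu)=O(N^{-1/3}).
$$
Applying \eqref{gram} to the new potential we find, uniformly in $z\le0$,
$$
\#\Sigma_\nu\int_{-\infty}^z\phi_\varsigma\phi_{\varsigma'}=\int_{-\infty}^z(\phi_\nu^0)^2+O(N^{-1/3}).
$$
Choose $\psi$ equal to $1$ on $[-Z+1,-1/4]$. Integration against $-\psi'$ gives \eqref{rankone} with $\psi_\nu:=\int\psi(\phi^0_\nu)^2$.

Finally, the P\"oschl--Teller eigenvalues are $-(N-k)^2$ for real $N$ as well. Differentiating in $N$ gives $\int\cosh^{-2}z\,(\phi_\nu^0)^2=2\nu/(2N+1)\le3/5$. So the even probability density $(\phi^0_\nu)^2$ has mass at most $2/3$ on $|z|\le1/4$, and $\psi_\nu\ge1/7$. \qed

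\section{Proof of Theorem \ref{thm:qm}}\label{sec:qm}

All the estimates in this section are uniform in $\la\in\cP_n$. The constants $c,C$ may depend on $A$. The exponents $C_1,C_2,C_3,C_*$ do not.

Let $\bar V_0$ be the mean of the trigonometric polynomial $\bar V$ in (B4), and solve $\om\cdot\partial_\f\Theta=\bar V-\bar V_0$. Conjugation by $e^{-\ii\e\Theta}$ replaces $V$ by $V-\bar V$ and $m$ by $m-\e\bar V_0$. It affects \eqref{qm1}--\eqref{qm2} only by constants. We may therefore assume $\bar V=0$.

\subsection{Normal form near the band}

We shrink $I$ and $s_0$ whenever needed. By (B1)--(B2), the covectors dual to $\partial_s\gamma$ form an embedded cylinder in $T^*M$ on which the Liouville form is $ds$. This cylinder is Lagrangian. By Weinstein's neighbourhood theorem its parametrisation extends to a symplectomorphism $\mathcal K$, defined near the zero section of $T^*((\RR/T\ZZ)\times I)$. We denote by $(\sigma,\zeta)$ the variables dual to $(s,z)$.

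We may assume that, for $|s|<s_0$,
\begin{equation}\label{standard}
\mathcal K(s,z,\sigma,\zeta)=(1+\sigma)ds+\zeta dz .
\end{equation}
Indeed $\mathcal K$ differs there from \eqref{standard} by a map fixing the zero section, which can be cut off through its generating function.

On the zero section the Hamiltonian $\mathsf p:=|\xi|_g^2\circ\mathcal K$ has vector field $2\partial_s$. So $\mathsf p=1+2\sigma+O(\sigma^2+\zeta^2)$. Let $a(z)$ be the mean in $s$ of the coefficient of $\zeta^2$. The linearised Poincar\'e map is the shear with coefficient $Ta(z)$, hence $a\ne0$ by (B3). Replacing $z$ by a large multiple of $\int|a|^{-1/2}dz$, we achieve that
$$
a\ne0\mbox{ is constant},\qquad I\supset[-Z-3,Z+3].
$$

We use the following standard quantisation of $\mathcal K$; see \cite{CdV} and \cite[Proposition 2.1, Theorem 2.4]{HS}. (The latter is written for analytic data; for smooth data the errors are $O(\hbar^\infty)$.) Suppose that $T/\hbar$ lies in the coset of $2\pi\ZZ$ determined by the Maslov index. Then there is a microlocally unitary semiclassical Fourier integral operator $\cU$, associated with $\mathcal K$, which transforms Weyl symbols by composition with $\mathcal K$ up to $O(\hbar^2)$. Locally, two such operators differ by a pseudodifferential operator with constant principal symbol.

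The map \eqref{standard} is quantised in this sense by $\cU_0v:=e^{\ii s/\hbar}|\partial_z\gamma|^{-1/2}v$. So, for $|s|<s_0$, $\cU_0^{-1}\cU$ is microlocally a constant times $e^{\ii\hbar\mathsf Q}$, with $\mathsf Q$ self-adjoint. We cut off $\mathsf Q$ and multiply $\cU$ by the inverse of the resulting factor. In this way
\begin{equation}\label{U0}
\cU=\cU_0\quad\mbox{microlocally near the zero section over }|s|<s_0 .
\end{equation}
Inserting cut-offs, we also arrange that $\cU$ is compactly microlocalised and takes values in $C_c^\infty(\Omega)$.

The operator $-\hbar^2\Delta_g$ has zero subprincipal symbol, so its transformed symbol is real and equal to $\mathsf p+O(\hbar^2)$. Replace the transformed symbols of $-\hbar^2\Delta_g$ and $V$ by their Taylor polynomials in $(\sigma,\zeta)$ of degree less than $J$. Then $-\Delta_g$ and $V$ correspond to symmetric differential operators
\begin{equation}\label{taylor}
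P=\hbar^{-2}+2\hbar^{-1}D_s+\sum_{k\ge0}\hbar^kP_k,\qquad\mathcal V=V\circ\gamma+\sum_{k\ge1}\hbar^k\mathcal V_k .
\end{equation}
The sums are finite. The $P_k$ and $\mathcal V_k$ have order at most $k+2$, and their coefficients are bounded in $C^\infty$ uniformly in $\hbar$. If $\Pi_0$ denotes the average in $s$, then
\begin{equation}\label{P0}
\Pi_0P_0\Pi_0=(aD_z^2+a_0(z))\Pi_0
\end{equation}
with $a_0$ real and independent of $J\ge3$.

\subsection{Choice of the perturbation}

Fix $\vartheta=(0,0,0,\vartheta_4,\dots,\vartheta_d)$ with $1,\vartheta_4,\dots,\vartheta_d$ rationally independent.

\begin{lemma}\label{lem:dioph}
There is $C_1$ such that, for $h$ small and $\la\in\cP_n$, there are $\tau\in h\NN\cap[h^{-1},h^{-C_1}]$ and $p\in(1,0,\dots,0)+7\ZZ^d$ with
\begin{equation}\label{approx}
\tau\om=p+\vartheta+\eta,\qquad|\eta|\le Ch .
\end{equation}
\end{lemma}

\begin{proof}
Integrate a bump function of width $h$ along an orbit of the linear flow on $\RR^d/7\ZZ^d$, using its Fourier series and \eqref{dioph}. This shows that every orbit segment of length $h^{-C}$ is $h$-dense, with $C=C(n,d)$. It remains to round $\tau$ to $h\NN$.
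\end{proof}

Note that $K:=|p_3|$ lies in $[\tau/(2n),2n\tau]$. Set
$$
\mathcal J_K:=\{j\in\ZZ:\ 0\le j<K,\ j\equiv0,1\mbox{ or }3\bmod 7\}.
$$
Let $N\asymp h^{-6C_1-3}$ be even, and let $\hbar\asymp N^{-r-10}$ satisfy the quantisation condition.

Consider \emph{all} the pairs $(\tau,K)$ with $\tau\in h\NN\cap[h^{-1},h^{-C_1}]$ and $K\in\NN\cap[\tau/(2n),2n\tau]$. To each pair we allot $\ell$ even integers $\nu\in[N/2,3N/5]$, all distinct, and for these we put
$$
\Sigma_\nu:=\{j/(a\tau):\ j\in\mathcal J_K\}.
$$
The total number of points is $O(h^{-3C_1-1})\le\sqrt N$. So Proposition \ref{prop:1d} provides a potential $U$.

We label the coordinates of $\CC^3$ by $\iota\in\{0,1,3\}$. With $\cM$ as in \eqref{chern}, we define the real trigonometric polynomial
\begin{equation}\label{E}
E(\f):=\Big(\sum_{\iota,\iota'}e^{\ii(\iota-\iota')\f_1}\cM_{\iota\iota'}(7\f_1,\f_2)\Big)\sum_{|k|\le50n^2}e^{\ii k\f_3}.
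\end{equation}
Let $\theta(s)$ be smooth and real, with mean one and compact support in $|s|<s_0$. Let $\chi_0\in C_c^\infty(-Z-2,Z+2)$ be real and equal to $1$ for $|z|\le Z+1$. In the coordinates given by (B2) we set
$$
W:=\theta\chi_0\,(aU-a_0),\qquad\rho_h:=1+\tfrac12\hbar^2W,\qquad V_h:=V+\sqrt h\,E(\f)\theta(s)\psi(z).
$$
These functions do not depend on $\la$ and $A$. By \eqref{Ubounds}, $\rho_h\to1$ and $V_h\to V$ in $C^r$.

\subsection{The model operator}

A family $v=v_h$ of functions on $(\RR/T\ZZ)\times\RR$ is called \emph{admissible} if, for some $C$, all multi-indices $k$ and all $Z'>Z$,
$$
\|\partial^kv\|\le C_kN^{C+|k|},\qquad\|\partial^kv\|_{L^2(|z|\ge Z')}=O(h^\infty).
$$
A family depending also on $\f$ is admissible if it is a trigonometric polynomial of degree $O(h^{-C})$ with uniformly admissible coefficients. Up to $O(h^\infty)$, an admissible family has $(s,z)$-frequencies at most $N^2\ll\hbar^{-1}$. So it is microlocalised on the zero section over $|z|\le Z$. Set
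$$
\cL_0:=(\ii\om\cdot\partial_\f+\hbar^{-2}+m+aH)\Pi_0+2\hbar^{-1}D_s .
$$

\begin{lemma}\label{lem:model}
There is a symmetric operator $\cB=-\e\sqrt h\,E\psi\Pi_0+\cB'$, which preserves admissibility and shifts the Fourier modes in $\f$ by a bounded amount, such that for admissible $v,v'$
\begin{gather*}
\langle\cU v,\cU v'\rangle=\langle v,v'\rangle+O(h^\infty),\\
\|L_\la^h\,\cU v\|\le\|(\cL_0+\cB)v\|+\delta\|v\|+O(h^\infty).
\end{gather*}
On the modes $e^{\ii l\cdot\f}$ with $|\om\cdot l-\hbar^{-2}|\le CN^2$ one has
\begin{equation}\label{Bprime}
\|\cB'\|\le CN^4,\qquad\|\Pi_0\cB'\Pi_0\|\le C\hbar N^6 .
\end{equation}
\end{lemma}

\begin{proof}
The first identity is microlocal unitarity. Multiplication by $W$ or by $\theta\psi$ preserves admissibility. By (B2) and \eqref{U0} it commutes with $\cU$ on admissible families, up to $O(h^\infty)$ in every Sobolev norm.

The Taylor remainders neglected in \eqref{taylor} vanish to order $J$ on the zero section. So their contribution is at most
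$$
C\hbar^{J-2}\sum_{|k|\le J}\|\partial^k(\rho_hv)\|+C\hbar^{J}\sum_{|k|\le J}\|\partial^kv\|+O(h^\infty)\le C\hbar^{-2}(\hbar N^2)^J\|v\|+O(h^\infty).
$$
For $J$ large the coefficient of $\|v\|$ is less than $\delta$. Up to this error $L^h_\la\cU v$ equals $\cU\cL v$, where
$$
\cL:=\ii\om\cdot\partial_\f+m+\rho_hP\rho_h-\e\mathcal V-\e\sqrt hE\theta\psi .
$$

Let $\mathcal A:=P_0+W-\e V\circ\gamma-\e\sqrt hE\theta\psi$. On $|z|<Z+1$, by \eqref{P0} and $\bar V=0$, we have $\Pi_0\mathcal A\Pi_0=(aH-\e\sqrt hE\psi)\Pi_0$. Hence in this region $\cL=\cL_0-\e\sqrt hE\psi\Pi_0+\cB_1$, with
$$
\cB_1:=(\ii\om\cdot\partial_\f+\hbar^{-2}+m)(1-\Pi_0)+(\mathcal A-\Pi_0\mathcal A\Pi_0)+\mathcal A' .
$$
Here $\mathcal A'$ collects the terms carrying a positive power of $\hbar$.

Let $\mathsf S$ be a smooth cut-off to $(s,z)$-frequencies $O(N^2)$, followed by a cut-off to $|z|<Z+1$ equal to $1$ near $[-Z,Z]$. Both $\mathsf S$ and $\mathsf S^*$ commute with $\Pi_0$, and they act as the identity on admissible families up to $O(h^\infty)$. Then $\cB':=\mathsf S^*\cB_1\mathsf S$ has the required properties.
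\end{proof}

\subsection{The singular sites}

Fix $\la\in\cP_n$. Take $\tau,p$ from Lemma \ref{lem:dioph}, and one of the integers $\nu$ allotted to $(\tau,K)$, $K=|p_3|$. For $j\in\mathcal J_K$ let $\phi_j$ be the eigenfunction of Proposition \ref{prop:1d} with $aH\phi_j=(-a\nu^2+j/\tau)\phi_j$. It is admissible.

By the pigeonhole principle there is $k\ne0$ with $|k|\le C\tau/h$ and $|\om\cdot k|\le h/\tau$. Taking a multiple of $k$ and using \eqref{dioph}, we find $l^0\in\ZZ^d$ such that
$$
|\om\cdot l^0-\hbar^{-2}-m+a\nu^2|\le h/\tau,\qquad|l^0|\le h^{-C_2}.
$$
By \eqref{approx}, the eigenvalue of $\cL_0$ on $e^{\ii(l^0+l)\cdot\f}\phi_j$ is
\begin{equation}\label{divisor}
\tau^{-1}\big(j-p\cdot l-\vartheta\cdot l-\eta\cdot l+O(h)\big).
\end{equation}
We call $(l,j)$ \emph{singular} if $j=p\cdot l+\vartheta\cdot l$. This means that $l_4=\dots=l_d=0$ and $j=p\cdot l$. Since $p\cdot l\equiv l_1\bmod7$, the singular sites are in bijection with the pairs $(y,\iota)\in\ZZ^2\times\{0,1,3\}$, through
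$$
l(y,\iota):=(7y_1+\iota,\ y_2,\ l_3,\ 0,\dots,0),
$$
where $l_3$ is the unique integer with $0\le p\cdot l<K$. We denote by $\Phi_{y,\iota}$ the corresponding normalised eigenfunctions, and identify their span with $\ell^2(\ZZ^2;\CC^3)$. Set
$$
\mu:=-\e\sqrt h\,\psi_\nu/\#\mathcal J_K,\qquad\mbox{so that }|\mu|\asymp\sqrt h/\tau .
$$

\begin{lemma}\label{lem:sing}
The compression of $\cL_0-\e\sqrt hE\psi\Pi_0$ to the singular sites is $\mu(\cM+\alpha\cdot y+R_0)$. Here $h^{C_3}\le|\alpha|\le C\sqrt h$, and $R_0$ has bounded range and norm $o(1)$.
\end{lemma}

\begin{proof}
On a singular site $l_3=-(p_1l_1+p_2l_2)/p_3+O(1)$. So \eqref{divisor} equals $\mu(\alpha\cdot y+O(\sqrt h))$, with
$$
\alpha:=-(\tau\mu)^{-1}(7\eta_1',\eta_2'),\qquad\eta_i':=\eta_i-\eta_3p_i/p_3=O(h).
$$
The lower bound on $|\alpha|$ follows from $\eta_1'=\tau(\om_1p_3-\om_3p_1)/p_3$ and \eqref{dioph}.

The six differences $\iota-\iota'$ with $\iota\ne\iota'$ are distinct and non-zero modulo $7$, and $\cM(k)$ has zero diagonal. Hence the Fourier coefficient of the first factor of \eqref{E} at $(7(y_1-y_1')+\iota-\iota',\,y_2-y_2')$ is the matrix element of $\cM$ between $(y,\iota)$ and $(y',\iota')$. When it is not zero, the third components of $l(y,\iota)$ and $l(y',\iota')$ differ by at most $1+(10|p_1|+|p_2|)/K\le50n^2$. So the second factor of \eqref{E} contributes $1$. We conclude by \eqref{rankone}.
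\end{proof}

\subsection{Reduction to the singular sites}

Choose an integer $k_0$ with $N^4h^{k_0/3}\le\delta$. Let $\mathcal D\subset\ZZ^d$ be a neighbourhood of bounded width of $\{l(y,\iota):|\alpha\cdot y|\le6\}$, wide enough to contain the modes reached by $k_0+2$ applications of $\cB$. We compress all the operators to the modes in $l^0+\mathcal D$. For $l\in\mathcal D$,
\begin{equation}\label{onD}
|\eta\cdot l|\le C\sqrt h,\qquad|\om\cdot l|\le C,\qquad|l_4|+\dots+|l_d|\le C .
\end{equation}
In particular \eqref{Bprime} applies. Let $\Pi$ be the projector on the singular sites, and set
$$
G:=\cL_0^{-1}(1-\Pi),\qquad Q:=|G|^{1/2}.
$$

\begin{lemma}\label{lem:G}
The operator $G$ is well defined and preserves admissibility, and
$$
\|Q\|\le C\tau^{1/2},\qquad\|Q\cB Q\|\le h^{1/3},\qquad\|Q\cB\Pi\|\le h^{1/3}\tau^{-1/2}.
$$
\end{lemma}

\begin{proof}
If $(l,j)$ is not singular, \eqref{onD} gives $|j-p\cdot l-\vartheta\cdot l|\ge c$. So the inverses of the non-singular eigenvalues \eqref{divisor} are $O(\tau)$, and for fixed $l$ the sum of their moduli is $O(\tau\log\tau)$. On the rest of the range of $\Pi_0$ we have $|\cL_0|\ge cN$, and on its kernel $|\cL_0|\ge c/\hbar$. Thus
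$$
\|Q\Pi_0\|\le C\tau^{1/2},\qquad\|Q(1-\Pi_0)\|\le C\hbar^{1/2}.
$$
By \eqref{rankone}, $\|\psi^{1/2}\phi_j\|^2\le C/\tau$. Moreover each $l$ carries at most one singular site. Estimating mode by mode we obtain
$$
\|\psi^{1/2}\Pi_0Q\|^2\le C\log\tau,\qquad\|\psi^{1/2}\Pi\|^2\le C/\tau .
$$
Together with \eqref{Bprime} these bounds give
\begin{align*}
\|Q\cB Q\|&\le C\big(\sqrt h\log\tau+\tau\hbar N^6+\sqrt{\tau\hbar}\,N^4\big),\\
\|Q\cB\Pi\|&\le C\big(\sqrt{h\tau^{-1}\log\tau}+\sqrt\tau\,\hbar N^6+\sqrt\hbar\,N^4\big).
\end{align*}
The estimates follow, because $\hbar\le CN^{-10}$ and $\tau\le hN$.

Admissibility is clearly preserved on the kernel of $\Pi_0$. On its range, each Fourier coefficient $u$ of $Gv$ has polynomially bounded norm. It solves $(H-\mathsf e)u=f$, with $f$ admissible and $\mathsf e=-\nu^2+O(1)$. The equation and \eqref{Ubounds} give the bounds on the derivatives. Moreover $U-\mathsf e\ge N^2/8$ for $|z|\ge Z$. So, for any real cut-off $\chi$ supported in $|z|>Z$,
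$$
\tfrac18N^2\|\chi u\|^2\le\|\chi'u\|^2+|\langle f,\chi^2u\rangle| .
$$
Iterating with nested cut-offs gives $u=O(h^\infty)$ on $|z|\ge Z'$. The same follows for its derivatives from the equation.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:qm} completed.}
Let $\mathcal G:=\sum_{k=0}^{k_0}G(-\cB G)^k$, which is self-adjoint and has bounded range in $l$. By Lemma \ref{lem:G},
$$
\|\Pi\cB\mathcal G\cB\Pi\|\le2h^{2/3}/\tau=o(|\mu|),
$$
and by \eqref{Bprime} also $\|\Pi\cB'\Pi\|=o(|\mu|)$. Therefore Lemma \ref{lem:sing} gives, on the singular sites in $\mathcal D$,
$$
\Pi(\cL_0+\cB-\cB\mathcal G\cB)\Pi=\mu(\cM+\alpha\cdot y+R).
$$
Here $R$, extended by zero, is self-adjoint with bounded range and norm $o(1)$. If $A>C_3$ and $h$ is small, Proposition \ref{prop:edge} applies and provides a vector $v$. We set
$$
w:=v-\mathcal G\cB v .
$$
By Lemma \ref{lem:G}, $w$ is admissible, $\Pi w=v$ and $\|w\|\le2$. A telescopic sum shows that
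$$
(\cL_0+\cB)w=\mu(\cM+\alpha\cdot y+R)v+(1-\Pi)(-\cB G)^{k_0+1}\cB v .
$$
By the choice of $\mathcal D$, the compression has no effect on this identity. The first term is $O(\delta)$, and the second is $O(N^4h^{k_0/3})=O(\delta)$. The modes of $w$ in $\f$ have size $O(h^{-C_2}+\delta^{-1})$. By Lemma \ref{lem:model}, $\cU w$ satisfies \eqref{qm1} if $A\ge C_2$.

Proposition \ref{prop:edge} also gives a site $(y,\iota)$ with $|y|\le10h^{-C_3}$ for which $f:=\cU\Phi_{y,\iota}$ satisfies
$$
|\langle\cU w,f\rangle|\ge c\,h^{C_3/2}\delta^{1/2},\qquad\|f\|_{r'}\le C\big(h^{-C_2}+h^{-C_3}+\hbar^{-1}\big)^{r'} .
$$
The power of $h$ in the last bound does not depend on $A$.

We repeat the construction for the $\ell$ values of $\nu$ allotted to $(\tau,K)$, and call $w_i$, $f_i$ the resulting functions $\cU w$, $f$. By \eqref{onD}, their modes $e^{\ii l\cdot\f}$ satisfy $\om\cdot l=\hbar^{-2}-a\nu^2+O(1)$. So $\langle w_i,f_{i'}\rangle=0$ for $i\ne i'$, and
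$$
\Big\|\sum_ic_iw_i\Big\|_{-r'}\ge\max_i\frac{|c_i|\,|\langle w_i,f_i\rangle|}{\|f_i\|_{r'}} .
$$
This gives \eqref{qm2} with $C_*$ independent of $A$. \qed

\appendix
\section{Proof of Proposition \ref{prop:edge}}

Let $\beta(y)$ be the truncation of $\alpha\cdot y$ to the interval $[-5,-1/4]$, and let $\mathcal S:=\{-5\le\alpha\cdot y\le-1/4\}$. Set
$$
\mathcal H:=\cM+\beta+\mathbf 1_{\mathcal S}R\mathbf 1_{\mathcal S},\qquad\mathsf P:=\mathbf 1_{[-\delta,\delta]}(\mathcal H).
$$
Note that $\|\mathcal H\|\le9$. We denote by $\mathbf 1_y$ the projector on the site $y$.

\medskip\noindent{\it Step 1: decay away from the interface.}
Let $\mathcal S_0:=\{-4\le\alpha\cdot y\le-3/4\}$. We claim that
\begin{equation}\label{decay}
\|\mathsf P\mathbf 1_y\|\le Ce^{-c\,{\rm dist}(y,\mathcal S_0)} .
\end{equation}
If $\alpha\cdot y>-3/4$, define $\mathcal H'$ by replacing $\beta$ with $\max(\beta,-3/4)$. Since $|\cM-1/2|\ge1/2$, we have $|\mathcal H'|\ge1/2-1/4-1/20=1/5$. If $\alpha\cdot y<-4$, the same bound holds with $\min(\beta,-4)$.

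For $2kK_0<{\rm dist}(y,\mathcal S_0)$, the operators $(1-\mathcal H^2/100)^k\mathbf 1_y$ and $(1-\mathcal H'^2/100)^k\mathbf 1_y$ coincide. As $\delta\le1/10$, this gives
$$
(1-10^{-4})^k\|\mathsf P\mathbf 1_y\|\le(1-4\cdot10^{-4})^k,
$$
which is \eqref{decay}.

\medskip\noindent{\it Step 2: the edge current.}
We use the following case of \cite[Theorem 1]{DZ}. Let a bounded self-adjoint finite range operator $\mathcal H$ agree, outside a strip, with two such operators $\mathcal H_\pm$ on the two sides. Suppose that $\mathcal H_\pm$ have a common spectral gap, and let $F$ be a smooth function rising from $0$ to $1$ across this gap. Let $\chi$ be the indicator of a half-plane whose boundary is transverse to the strip. Then $\ii\,{\rm Tr}(F'(\mathcal H)[\mathcal H,\chi])$ equals, up to sign, the difference of the Hall conductances of $\mathcal H_\pm$.

Here $\mathcal H_+=\cM-1/4$ and $\mathcal H_-=\cM-5$, with common gap $(-\delta,\delta)$. Their Fermi projectors differ by the top band of $\cM$, which has Chern number $\pm2$. So the modulus of the trace is a non-zero absolute constant.

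We take $0\le F'\le1/\delta$ and a half-plane bounded by the line $\RR\alpha$. Since $\|\mathbf 1_yF'(\mathcal H)\mathbf 1_{y'}\|\le\delta^{-1}\|\mathsf P\mathbf 1_y\|\|\mathsf P\mathbf 1_{y'}\|$, we get
$$
\sum_{{\rm dist}(y,\RR\alpha)\le K_0}\|\mathsf P\mathbf 1_y\|^2\ge c\delta .
$$
By \eqref{decay}, the sites with $|y|>10/|\alpha|$ contribute $O(e^{-c/|\alpha|})=o(\delta)$. The others are $O(1/|\alpha|)$ in number. So there is a unit vector $u$, supported at one site $y_0$ with $|y_0|\le10/|\alpha|$, such that $\|\mathsf Pu\|^2\ge c|\alpha|\delta$.

\medskip\noindent{\it Step 3: truncation.}
The unit vector $v_0:=\mathsf Pu/\|\mathsf Pu\|$ satisfies
$$
\|\mathcal Hv_0\|\le\delta,\qquad|v_0(y_0)|^2\ge c|\alpha|\delta,\qquad|v_0(y)|\le\|\mathsf P\mathbf 1_y\| .
$$
Multiply it by a $\delta$-Lipschitz cut-off, equal to $1$ for $|y|\le1/\delta$ and to $0$ for $|y|\ge2/\delta$. The commutator of this cut-off with $\mathcal H$ is $O(\delta)$. Then restrict to the strip $\{-9/2\le\alpha\cdot y\le-1/2\}$. By \eqref{decay} this strip contains $y_0$, and the restriction changes the vector by $O(\delta^{-1}e^{-c/|\alpha|})=O(\delta)$. On the resulting vector $v$, the operator $\mathcal H$ coincides with $\cM+\alpha\cdot y+R$. \qed

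\end{document}
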